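# The Brady–Watt fan of an arbitrary Coxeter group, and the dual Artin isomorphism

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brady and Watt attached a cone to each noncrossing partition of a finite Coxeter group with a bipartite Coxeter element. They proved that these cones form a complete simplicial fan, linearly isomorphic to the cluster fan. We extend this theorem to every Coxeter group of finite rank and every Coxeter element, with no crystallographic hypothesis. The fan has no boundary, and it is complete exactly when the group is finite. We also prove a sign rule for its walls. From this rule we deduce that every dual Artin group is canonically isomorphic to the corresponding Artin group.

## 1. Introduction

### 1.1 Setting

Let $(W,S)$ be a Coxeter system with $S=\{s_1,\dots,s_n\}$ and Coxeter matrix $(m_{ij})$, and let $c=s_1\cdots s_n$. The numbering is arbitrary, so $c$ is an arbitrary Coxeter element.

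For $i\ne j$ put $q_{ij}=2\cos(\pi/m_{ij})$ if $m_{ij}<\infty$, and otherwise choose any real number $q_{ij}=q_{ji}\ge2$. Let $V$ be the real vector space with basis $\alpha_1,\dots,\alpha_n$ and symmetric form $(\alpha_i,\alpha_i)=2$, $(\alpha_i,\alpha_j)=-q_{ij}$. Let $\omega_1,\dots,\omega_n\in V^*$ be the dual basis. The group $W$ acts faithfully on $V$, with roots $\Phi=\Phi^+\sqcup-\Phi^+$ and reflections $s_\beta v=v-(\beta,v)\beta$. Put $\operatorname{Inv}(w)=\Phi^+\cap w(-\Phi^+)$.

Let $\ell_T$ be reflection length, and write $u\preceq w$ if $\ell_T(u)+\ell_T(u^{-1}w)=\ell_T(w)$. The set of noncrossing partitions is $\mathrm{NC}=\{w:w\preceq c\}$. For $w\in\mathrm{NC}$, let $W_w$ be generated by the reflections $t\preceq w$, and let $\Delta_w\subset\Phi^+$ be its canonical simple system. Following [BW], define

$$F(w)=\{x\in V^*: x(\delta)\le0\text{ for }\delta\in\Delta_w,\quad x(\theta)\ge0\text{ for }\theta\in\Delta_{cw^{-1}}\}.$$

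A **$c$-sequence** is a sequence $(\beta_1,\dots,\beta_k)$ of positive roots whose *product* $s_{\beta_1}\cdots s_{\beta_k}$ lies in $\mathrm{NC}$ and has reflection length $k$. Its entries are called **$c$-roots**. It is **acute** if $(\beta_i,\beta_j)\ge0$ for all $i\neq j$, and **obtuse** if $(\beta_i,\beta_j)\le0$ for all $i\ne j$.

For $J\subset\{1,\dots,n\}$, let $c_J\in W_J$ be the subword of $c$ with indices in $J$. A set $A=A^+\cup\{-\alpha_i:i\notin J\}$ is **compatible** if $A^+$ can be ordered as an acute $c_J$-sequence in $W_J$. The **cluster fan** consists of the cones spanned by compatible sets. For finite $W$ it is the usual cluster fan of [FZ, Re]; see the remark after Lemma 5.4.

Finally, define bilinear forms $E$ and $\Omega$ on $V$ by

$$E(\alpha_i,\alpha_j)=\begin{cases}0&i<j,\\1&i=j,\\-q_{ij}&i>j,\end{cases}\qquad \Omega(v,v')=E(v,v')-E(v',v).$$

Thus $(v,v')=E(v,v')+E(v',v)$.

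### 1.2 Results

A *fan* is a possibly infinite set of polyhedral cones, closed under taking faces, in which any two cones meet in a common face.

**Theorem A.** *For every $W$, $c$ and $(q_{ij})$ as above, the following hold.*

1. *The cones $F(w)$, $w\in \mathrm{NC}$, are distinct, simplicial and $n$-dimensional. They are the maximal cones of a fan $\mathcal F_c$.*
2. *Every $(n-1)$-dimensional cone of $\mathcal F_c$ lies in exactly two maximal cones. The fan is complete if and only if $W$ is finite.*
3. *A piecewise linear homeomorphism $V\to V^*$, linear on each cone of the cluster fan, carries the cluster fan onto $\mathcal F_c$. If $c$ is bipartite, the two fans are linearly isomorphic.*
4. *Let $\alpha$ be a $c$-root and let $\beta\in\operatorname{Inv}(s_\alpha)\setminus\{\alpha\}$. Then $\Omega(\alpha,\beta)\ne0$, and $\Omega(\alpha,\beta)\,x(\beta)\ge0$ on every $(n-1)$-dimensional cone of $\mathcal F_c$ contained in $\alpha^\perp$.*

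Let $G$ be the Artin group of $W$, with generators $\sigma_1,\dots,\sigma_n$. The **dual Artin group** $G_c^*$ has a generator $\langle\alpha\rangle$ for each $c$-root $\alpha$. Its relations are $\langle\beta_1\rangle\cdots\langle\beta_k\rangle=\langle\beta'_1\rangle\cdots\langle\beta'_k\rangle$ for any two $c$-sequences with the same product.

**Theorem B.** *For every $W$ and $c$, the assignment $\sigma_i\mapsto\langle\alpha_i\rangle$ defines an isomorphism $G\to G_c^*$. If $s_{i_1}\cdots s_{i_r}$ is a reduced word for $s_\alpha$ and $\beta_l=s_{i_1}\cdots s_{i_{l-1}}\alpha_{i_l}$, then the inverse sends $\langle\alpha\rangle$ to*

$$\sigma_\alpha=\sigma_{i_1}^{e_1}\cdots\sigma_{i_r}^{e_r},\qquad e_l=\begin{cases}+1&\Omega(\alpha,\beta_l)\le0,\\-1&\Omega(\alpha,\beta_l)>0.\end{cases}\tag{1}$$

### 1.3 Previous results, and what is new

The main theorem of Brady and Watt [BW] is Theorem A(1)–(3) for finite $W$ and bipartite $c$. The best extensions known to me are these.

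- Reading and Speyer treat all $c$ for finite $W$ by means of Cambrian fans [RS1]. For arbitrary $W$ they obtain a fan in the interior of the Tits cone [RS2]. It is indexed by sortable elements, which in general account for only some of the noncrossing partitions.
- For crystallographic root systems, Theorem A is essentially known through hereditary algebras and cluster algebras. See [IT, IS, ST, HK] for (1)–(3). Part (4), which places the walls in $\alpha^\perp$ in a single shard, is related to [DST].
- For real exchange matrices, Akagi and Chen [AC] construct a $g$-vector fan by mutation, assuming sign-coherence and related hypotheses. Under the same hypotheses, Akagi and Yurikusa [AY] show that it is complete exactly in finite type. The cases in which [AY] records these hypotheses as proved are rescaled integer matrices, rank two, and finite Coxeter type.
- Wegener [We] proved for all $W$ that each $w\in\mathrm{NC}$ is a Coxeter element of $W_w$. This is Proposition 4.3 below. We include a short proof, since it follows from tools that we need anyway.

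Theorem A is new for general infinite non-crystallographic root systems, and it is unconditional.

The isomorphism in Theorem B is a well-known conjecture; see [OB] for its status in 2026. It was known for finite $W$ [Be, BW0], affine $W$ [MS], rank three [DPS], certain combinations of these [Res], and when all $m_{ij}\ge4$ [OB]. The last paper also reports related unpublished work of Kluitmann on large type. To my knowledge the conjecture was open even for simply laced $W$.

**Sources of the method.** We unfold $W$ to a quiver using Chebyshev polynomials, in the spirit of [Cr, HL, We]. We allow the quiver to be infinite in order to cover all real $q_{ij}\ge2$. Lemma 3.2 adapts an argument of Ringel [Ri2]. The use of torsion classes and semistability follows [IT]. Lemma 6.1 uses the reflection functors of [BK], much as in [DST]. The signed lifts in Section 7 are Dyer's Mikado braids (see [DG]). For finite $W$, dual generators have been related to Mikado braids and shards in [DG, NT].

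## 2. Sequences of roots

Write $|\beta|$ for the positive root among $\pm\beta$. A *Hurwitz move* replaces adjacent entries $(\alpha,\beta)$ by $(|s_\alpha\beta|,\alpha)$ or by $(\beta,|s_\beta\alpha|)$. These moves preserve $c$-sequences and their products. Subsequences of $c$-sequences are $c$-sequences, and every $c$-sequence extends on either side to one of length $n$.

Besides standard facts about root systems, we use two results.

- One has $\ell_T(c)=n$, and every $c$-sequence of length $n$ is obtained from $(\alpha_1,\dots,\alpha_n)$ by Hurwitz moves [IS, BDSW].
- A set of positive roots is the canonical simple system of the reflection subgroup it generates if and only if each of its two-element subsets is. See [Dy], and [BD] for general $q_{ij}$.

Every $c$-sequence satisfies

$$E(\beta_i,\beta_i)=1,\qquad E(\beta_i,\beta_j)=0\quad(i<j).\tag{2}$$

Indeed, this holds for $(\alpha_1,\dots,\alpha_n)$ and is preserved by Hurwitz moves. In particular a $c$-sequence is linearly independent.

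Given a $c$-sequence $(\beta_1,\dots,\beta_k)$, put

$$\varepsilon_i=s_{\beta_1}\cdots s_{\beta_{i-1}}\beta_i,\qquad \eta_i=s_{\beta_k}\cdots s_{\beta_{i+1}}\beta_i.$$

Moving the $i$th entry to the front or to the back shows that $(|\varepsilon_i|,\beta_j)$ and $(\beta_j,|\eta_i|)$ are $c$-sequences for $j\ne i$. Both $\varepsilon_i-\beta_i$ and $\eta_i-\beta_i$ lie in the span of the other entries. Hence

$$E(\varepsilon_i,\beta_j)=E(\beta_j,\eta_i)=\begin{cases}1&i=j,\\0&i\neq j.\end{cases}\tag{3}$$

In particular, the roots $\pi_i=s_1\cdots s_{i-1}\alpha_i$, which make up $\operatorname{Inv}(c)$, satisfy $E(\pi_i,\cdot)=\omega_i$.

**Lemma 2.1.** *The product $u$ of a $c$-sequence is determined by its span $U$.*

*Proof.* Telescoping gives $(1-u)y=\sum_i(\beta_i,y)\varepsilon_i\in U$ for all $y\in V$. By (3), $E((1-u)y,v)=(y,v)$ for all $v\in U$. By (2), $E$ is nondegenerate on $U$, so this determines $(1-u)y$. ∎

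## 3. Blocks of modules

### 3.1 The unfolded quiver

Define polynomials by $U_0=1$, $U_1=X$ and $U_{k+1}=XU_k-U_{k-1}$. For $i<j$ let $R_{ij}=\mathbb Z[X]/(U_{m_{ij}-1})$, or $R_{ij}=\mathbb Z[X]$ if $m_{ij}=\infty$. This ring has basis $\{U_k:0\le k<m_{ij}-1\}$. In this basis, multiplication by $X$ is the adjacency matrix of a path.

Let $R=\bigotimes_{i<j}R_{ij}$, with product basis $\Lambda$, and let $X_{ij}=X_{ji}$ be the variable of $R_{ij}$. Let $r\bullet r'$ be the inner product for which $\Lambda$ is orthonormal. Multiplication by any element of $R$ is self-adjoint.

There is a ring homomorphism $d:R\to\mathbb R$ with $d(X_{ij})=q_{ij}$. We have $U_k(2\cos\phi)=\sin((k+1)\phi)/\sin\phi$, and $U_k(q)\ge k+1$ for $q\ge2$. So $d(\lambda)\ge1$ for all $\lambda\in\Lambda$, and only finitely many $\lambda$ have $d(\lambda)$ below a given bound.

Let $K=R^n$, with basis $\mathbf e_i$, and extend $d$ to $K\to V$ by $\mathbf e_i\mapsto\alpha_i$. Define an $R$-bilinear form $E_R$ and simple reflections on $K$ by replacing $q_{ij}$ with $X_{ij}$.

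These reflections define an action of $W$, for which $d$ is equivariant. To check the braid relations, note that real characters separate the elements of $R$. If $m_{ij}<\infty$, each character sends $X_{ij}$ to some $2\cos(k\pi/m_{ij})$ with $0<k<m_{ij}$. It therefore sends $s_is_j$ to a plane rotation of order dividing $m_{ij}$.

A *lift* of $\alpha\in\Phi$ is an element $\tilde\alpha=w\mathbf e_i$ with $d\tilde\alpha=\alpha$. Put $\chi(v,v')=E_R(v,v')\bullet1$. The elements $\lambda\tilde\alpha$, $\lambda\in\Lambda$, form a $\chi$-orthonormal $\mathbb Z$-basis of the $(-1)$-eigenlattice $R\tilde\alpha$ of $s_\alpha$. Such a basis is unique up to signs, and $d(\lambda\tilde\alpha)=d(\lambda)\alpha$ fixes the signs. So the set $\{\lambda\tilde\alpha\}$ does not depend on the lift.

Let $Q$ be the quiver with vertices $(i,\lambda)$, and with $(X_{ij}\lambda)\bullet\mu$ arrows $(i,\lambda)\to(j,\mu)$ whenever $i>j$. It is acyclic and locally finite. A *module* is a complex representation of $Q$ of finite total dimension. Its dimension vector $[M]$ lies in $K$, the vertex $(i,\lambda)$ corresponding to $\lambda\mathbf e_i$.

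Write $dM=d[M]$, and write $x(M)=x(dM)$ for $x\in V^*$. The vector $dM$ has nonnegative coordinates, and it vanishes only for $M=0$.

Any finite set of modules is supported on a finite full subquiver, so the following standard facts apply. We write $\operatorname{Ext}$ for $\operatorname{Ext}^1$. A subcategory is *wide* if it is closed under kernels, cokernels and extensions.

- The category is hereditary, and $\chi([M],[N])=\dim\operatorname{Hom}(M,N)-\dim\operatorname{Ext}(M,N)$. In particular, vanishing of $\operatorname{Ext}(M,N)$ passes to submodules of $M$ and to quotients of $N$.
- Indecomposable objects of the bounded derived category are shifts of modules.
- A module without self-extensions is determined by its dimension vector.
- If $M,N$ are indecomposable and $\operatorname{Ext}(N,M)=0$, then every nonzero map $M\to N$ is injective or surjective [HR, Lemma 4.1].
- Given pairwise Hom-orthogonal modules with endomorphism ring $\mathbb C$, the modules filtered by them form a wide subcategory [Ri1].

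### 3.2 Blocks

**Proposition 3.1.** *For each $c$-root $\alpha$ there is a unique family $\mathcal B_\alpha=\{M_\alpha^\lambda\}_{\lambda\in\Lambda}$ of modules with $[M_\alpha^\lambda]=\lambda\tilde\alpha$, such that the following hold.*

*(B1) Members of $\mathcal B_\alpha$ have endomorphism ring $\mathbb C$. There are no nonzero maps between distinct members, and $\operatorname{Ext}(\mathcal B_\alpha,\mathcal B_\alpha)=0$.*

*(B2) If $(\alpha,\beta)$ is a $c$-sequence, then $\operatorname{Hom}(\mathcal B_\alpha,\mathcal B_\beta)=\operatorname{Ext}(\mathcal B_\alpha,\mathcal B_\beta)=0$.*

*(B3) A wide subcategory containing the families of a $c$-sequence also contains those of every Hurwitz equivalent sequence.*

We call $\mathcal B_\alpha$ the *block* of $\alpha$.

*Proof.* Uniqueness up to isomorphism and reindexing follows from (B1). For $(\alpha_1,\dots,\alpha_n)$, take the simple modules. We show that existence propagates along a move $(\alpha,\beta)\to(|s_\alpha\beta|,\alpha)$ in a sequence of length $n$. The inverse move is dual.

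Since $(\lambda r)\bullet\mu=\lambda\bullet(r\mu)$, only finitely many $M_\alpha^\lambda$ are nonzero at a given vertex. So only finitely many of them have nonzero Hom or Ext with a given module. For $N=M_\beta^\mu$, form the coevaluation triangle

$$N'\to N\to\bigoplus_\lambda \operatorname{RHom}(N,M_\alpha^\lambda)^*\otimes M_\alpha^\lambda\to N'[1].\tag{4}$$

By (B1), $\operatorname{RHom}(N',\mathcal B_\alpha)=0$. Together with (B2), this gives

$$\operatorname{RHom}(N_1',N_2')\cong\operatorname{RHom}(N_1',N_2)\cong\operatorname{RHom}(N_1,N_2)\qquad(N_1,N_2\in\mathcal B_\beta).$$

So the objects $N'$ are shifts of modules satisfying (B1).

By (B2), $E_R(\tilde\alpha,\tilde\beta)=0$. Hence

$$[N']=\mu\tilde\beta-\mu E_R(\tilde\beta,\tilde\alpha)\tilde\alpha=\mu\, s_\alpha\tilde\beta.$$

The underlying module has class $\pm\mu s_\alpha\tilde\beta$. Applying $d$ shows that the sign is that of the root $s_\alpha\beta$. These modules therefore form the new block. The remaining cases of (B2) follow from (4), and (B3) follows from its long exact cohomology sequence. ∎

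From now on, a root or a set of roots inside Hom or Ext stands for all members of the corresponding blocks. Put

$$\hom(\alpha,M)=\sum_\lambda d(\lambda)\dim\operatorname{Hom}(M_\alpha^\lambda,M),$$

and define $\operatorname{ext}(\alpha,M)$, $\hom(M,\alpha)$ and $\operatorname{ext}(M,\alpha)$ in the same way. The coefficient of $\lambda$ in $E_R(v,v')$ is $\chi(\lambda v,v')=\chi(v,\lambda v')$. Therefore

$$E(\alpha,dM)=\hom(\alpha,M)-\operatorname{ext}(\alpha,M),\qquad E(dM,\alpha)=\hom(M,\alpha)-\operatorname{ext}(M,\alpha).\tag{5}$$

**Lemma 3.2.** *In a $c$-sequence, suppose that $\operatorname{Hom}(\beta_j,\beta_i)\ne0$, where $i<j$ and $j-i$ is minimal. Then $(\beta_i,\beta_j)>0$, and one of $\beta_i,\beta_j$ is orthogonal to every $\beta_l$ with $i<l<j$.*

*Proof.* Take a nonzero map $M\to N$ with $M\in\mathcal B_{\beta_j}$ and $N\in\mathcal B_{\beta_i}$. It is injective or surjective.

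Suppose it is injective. For $l\ge i$ we have $\operatorname{Ext}(N,\beta_l)=0$, hence $\operatorname{Ext}(M,\beta_l)=0$. So $E(dM,\beta_l)=\hom(M,\beta_l)$. This is positive for $l=i$ and, by minimality, zero for $i<l<j$. By (2), it is a positive multiple of $(\beta_j,\beta_l)$ for $l<j$.

If the map is surjective, then $\operatorname{Ext}(\beta_l,N)=0$ for $l\le j$, and the same argument applies to $E(\beta_l,dN)$. ∎

**Lemma 3.3.** *A $c$-sequence is obtuse if and only if there are no nonzero maps between its distinct blocks. If $A$ is an acute $c$-sequence, then $\operatorname{Ext}(A,A)=0$.*

*Proof.* The first statement follows from (5) and from Lemma 3.2 applied to pairs.

For the second, let $(\alpha,\beta)$ be a $c$-sequence with $\operatorname{Ext}(N,M)\ne0$ for some $N\in\mathcal B_\beta$ and $M\in\mathcal B_\alpha$. The cohomology sequence of (4) embeds $M$ in $H^0(N')$. So $N'$ is a module, $s_\alpha\beta$ is positive, and $\operatorname{Hom}(\alpha,s_\alpha\beta)\neq0$. Lemma 3.2, applied to $(s_\alpha\beta,\alpha)$, gives $(s_\alpha\beta,\alpha)>0$. That is, $(\alpha,\beta)<0$. ∎

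For acute $A$, let $\operatorname{Gen}A$ consist of the quotients of finite direct sums of members of its blocks. Let $t_AM$ be the largest submodule of $M$ in $\operatorname{Gen}A$. Lemma 3.3 and the long exact sequence for Hom give

$$\operatorname{Ext}(A,\operatorname{Gen}A)=0,\qquad\operatorname{Hom}(A,M/t_AM)=0.\tag{6}$$

## 4. The cones

**Lemma 4.1.** *Every $c$-sequence is Hurwitz equivalent to an obtuse one. An obtuse $c$-sequence is the canonical simple system of the group that it generates.*

*Proof.* The *height* of a root is the sum of its coordinates. The height of a $c$-root is a nonnegative integer combination of the numbers $d(\lambda)$. So each Hurwitz orbit contains a sequence of least total height.

Suppose this sequence is not obtuse. By Lemmas 3.2 and 3.3, after swapping orthogonal neighbours it has two adjacent entries with inner product $\kappa>0$. Let their heights be $h\le h'$.

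If $\kappa<2$, a Hurwitz move replaces $h'$ by $|h'-\kappa h|<h'$.

If $\kappa\ge2$, the pair generates an infinite dihedral group. It is therefore Hurwitz equivalent to an ordering of the simple system $\{a,b\}$ of that group, and it differs from $\{a,b\}$ because $\kappa>0$. Every other positive root of that group has both coefficients at least $1$ in the basis $a,b$. So the total height again decreases. Both cases contradict minimality.

Now let $(a,b)$ be an obtuse $c$-sequence. The modules filtered by $\mathcal B_a\cup\mathcal B_b$ form a wide subcategory. Every positive root of $\langle s_a,s_b\rangle$ occurs in the Hurwitz orbit of $(a,b)$, so by (B3) it is a nonnegative combination of $a$ and $b$. Thus $\{a,b\}$ is a canonical simple system. The pairwise criterion of Section 2 finishes the proof. ∎

Fix $w\in\mathrm{NC}$. Choose obtuse $c$-sequences $\Theta=(\gamma_1,\dots,\gamma_p)$ and $\Delta=(\gamma_{p+1},\dots,\gamma_n)$ with products $cw^{-1}$ and $w$. Let $F$ be the simplicial cone on which $\Theta$ is nonnegative and $\Delta$ is nonpositive.

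Define $\varepsilon_i$ and $\eta_i$ from $(\gamma_1,\dots,\gamma_n)$ as in Section 2. By (3), the rays of $F$ are spanned by

$$g_i=E(\varepsilon_i,\cdot)\quad(i\le p),\qquad g_j=-E(\cdot,\eta_j)\quad(j>p).$$

By obtuseness, $\varepsilon_i\in\operatorname{cone}\Theta$ for $i\le p$, and $\eta_j\in\operatorname{cone}\Delta$ for $j>p$. The sequences

$$\boldsymbol\varepsilon=(\varepsilon_p,\dots,\varepsilon_1),\qquad\boldsymbol\eta=(\eta_n,\dots,\eta_{p+1})$$

are Hurwitz equivalent to $\Theta$ and $\Delta$, and they are acute by (3). Write $tM=t_{\boldsymbol\varepsilon}M$.

**Lemma 4.2.** *For every module $M$ and every $x\in F$, we have $x(tM)\ge0\ge x(M/tM)$.*

*Proof.* It suffices to treat the rays, using (5). By (6), $\operatorname{Ext}(\boldsymbol\varepsilon,tM)=0$. By (B2), $\operatorname{Hom}(\boldsymbol\varepsilon,\boldsymbol\eta)=0$, so $\operatorname{Hom}(tM,\boldsymbol\eta)=0$. This proves the first inequality.

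Put $N=M/tM$. Then $\operatorname{Hom}(\boldsymbol\varepsilon,N)=0$, so $g_i(N)\le0$ for $i\le p$.

Let $N_0$ be the intersection of the kernels of all maps from $N$ to members of the blocks of $\boldsymbol\eta$. The dual of (6) gives $\operatorname{Ext}(N/N_0,\boldsymbol\eta)=0$ and $\operatorname{Hom}(N_0,\boldsymbol\eta)=0$. Also $\operatorname{Hom}(\boldsymbol\varepsilon,N_0)=0$.

The coordinates of $dN_0$ in the basis $(\gamma_l)$ are $E(\varepsilon_i,dN_0)$ for $i\le p$ and $E(dN_0,\eta_j)$ for $j>p$. They are all nonpositive. Since the $\gamma_l$ are positive roots, $N_0=0$. So $\operatorname{Ext}(N,\boldsymbol\eta)=0$, and $g_j(N)\le0$ for $j>p$. ∎

**Proposition 4.3** (cf. [We]). *All $c$-sequences with product $w$ are Hurwitz equivalent, and the obtuse ones are orderings of $\Delta_w$. In particular $F=F(w)$.*

*Proof.* Let $\Delta'$ be another obtuse sequence with product $w$, and let $\delta'\in\Delta'$. Then $(\boldsymbol\varepsilon,\Delta')$ is a $c$-sequence. So $g_i(\delta')=0$ for $i\le p$, and $tM=0$ for $M\in\mathcal B_{\delta'}$. Lemma 4.2 gives $\delta'\in\operatorname{cone}\Delta$.

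By symmetry $\operatorname{cone}\Delta=\operatorname{cone}\Delta'$, so $\Delta$ and $\Delta'$ have the same entries. By (2), two entries that appear in opposite orders are orthogonal. Hence $\Delta$ and $\Delta'$ are Hurwitz equivalent.

Lemma 4.1 now gives transitivity. So $\Delta$ generates $W_w$, and it is the canonical simple system. ∎

## 5. Proof of Theorem A(1)–(3)

### 5.1 The fan property

Following King [Ki], a module $M$ is *$x$-semistable* if $x(M)=0$ and $x(N)\le0$ for every submodule $N$. It is *$x$-stable* if, in addition, $M\neq0$ and $x(N)<0$ whenever $0\ne N\ne M$. The $x$-semistable modules form a wide subcategory whose simple objects are the $x$-stable modules. Put

$$L(x)=\{y\in V^*:y(M)=0\text{ for all $x$-semistable }M\}.$$

**Lemma 5.1.** *Let $x$ lie in the relative interior of a face $C$ of $F(w)$. If $x(\gamma_l)=0$, then every member of $\mathcal B_{\gamma_l}$ is $x$-semistable. Moreover, $L(x)=\operatorname{span}C$.*

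*Proof.* Suppose $x(\gamma_l)=0$, so that $x$ is a nonnegative combination of the $g_i$ with $i\ne l$. Let $N\subset M\in\mathcal B_{\gamma_l}$, and let $i\neq l$.

If $i\le p$, then $(\varepsilon_i,\gamma_l)$ is a $c$-sequence, so $\operatorname{Hom}(\varepsilon_i,N)=0$. If $i>p$, then $(\gamma_l,\eta_i)$ is a $c$-sequence, so $\operatorname{Ext}(N,\eta_i)=0$. In both cases $g_i(N)\le0$. This proves the first claim, and hence $L(x)\subset\operatorname{span}C$.

Conversely, let $M$ be $x$-semistable. Lemma 4.2 forces $x(tM)=x(M/tM)=0$. Each of $d(tM)$ and $d(M/tM)$ has weakly constant sign on $C$ and vanishes at a relative interior point. So both vanish on $C$, and so does $dM$. ∎

*Proof of Theorem A(1).* By Proposition 4.3, $F(w)$ is simplicial of dimension $n$. Those of its inward normal roots that are negative form $-\Delta_w$, and this set determines $w$ by Lemma 2.1.

Let $C$ and $C'$ be faces of cones $F(w)$ and $F(w')$ whose relative interiors meet. By Lemma 5.1 they have the same span. No point $z$ of the relative interior of $C'$ lies on a proper face of $C$, since $\dim L(z)=\dim C'=\dim C$. By connectedness, the relative interior of $C'$ lies in that of $C$. By symmetry $C=C'$.

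Now take $x$ in the relative interior of $F(w)\cap F(w')$. The smallest faces of $F(w)$ and $F(w')$ containing $x$ coincide, and each contains the intersection. So the intersection is a common face. ∎

### 5.2 Comparison with the cluster fan

For $v=\sum v_i\alpha_i$, put $v_+=\sum\max(v_i,0)\alpha_i$ and

$$\nu(v)=E(v_+,\cdot)+\sum_i\min(v_i,0)\,\omega_i.$$

Then $\nu(v)(\alpha_j)=v_j-\sum_{i>j}q_{ij}\max(v_i,0)$. This system is triangular, so $\nu:V\to V^*$ is a piecewise linear homeomorphism. It is linear on the cone spanned by any compatible set. Also $\nu(\beta)=E(\beta,\cdot)$ for $\beta\in\Phi^+$, and $\nu(-\alpha_i)=-\omega_i$.

**Lemma 5.2.** *Each $F(w)$ equals $\nu(\operatorname{cone}A)$ for some compatible set $A$.*

*Proof.* Put $\rho_i=\varepsilon_i$ for $i\le p$, and $\rho_i=-\varepsilon_i=c\eta_i$ for $i>p$. Then $g_i=E(\rho_i,\cdot)$ by (3), and $(|\rho_n|,\dots,|\rho_1|)$ is a $c$-sequence.

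If $\rho_i$ is negative, then $i>p$ and $-\rho_i\in\operatorname{Inv}(c)$. Hence $g_i=-\omega_l$ for some $l$. Let $J$ be the complement of the set of indices $l$ that arise in this way, and let $A^+$ be the set of positive $\rho_i$. Then $|A^+|=|J|$.

Let $\rho\in A^+$, $M\in\mathcal B_\rho$ and $N=M/tM$. Since $\operatorname{Ext}(\rho,N)=0$ and $E(\rho,\cdot)\in F(w)$, Lemma 4.2 gives $\hom(\rho,N)=E(\rho,dN)\le0$. So $N=0$. By Lemma 4.2 again, $\rho$ is nonnegative on $F(w)$.

Evaluating on the rays shows that $A^+$ is acute and supported in $J$. By Lemma 2.1 its product is $c_J$. Thus $A=A^+\cup\{-\alpha_l:l\notin J\}$ is compatible, and $\nu(A)=\{g_1,\dots,g_n\}$. ∎

**Lemma 5.3.** *Let $A$ be compatible. There is $w\in\mathrm{NC}$ such that $\nu(\operatorname{cone}A)$ is a face of $F(w)$, and such that $dM$ is nonpositive on $F(w)$ whenever $\operatorname{Hom}(A^+,M)=0$.*

*Proof.* Choose a minimal subsequence $P=(\beta_1,\dots,\beta_p)$ of $A^+$ with $\operatorname{Gen}P=\operatorname{Gen}A^+$. Let $u$ be its product, and put $w=u^{-1}c$. Use the notation of Section 4 for this $w$.

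Let $\mathcal U$ be the wide subcategory of modules filtered by the blocks of $\Theta=\Delta_u$. By Proposition 4.3 and (B3), it contains the blocks of $P$ and of $\boldsymbol\varepsilon$. Also $dM\in\operatorname{span}P$ for all $M\in\mathcal U$.

We claim that $\mathcal U\subset\operatorname{Gen}P$. By minimality, for each $i$ some $M\in\mathcal B_{\beta_i}$ has $N_i=M/t_{P\setminus\beta_i}M\ne0$. This module lies in $\mathcal U$, being a cokernel. By (5) and (6), $E(\beta_l,dN_i)$ is zero for $l\ne i$ and positive for $l=i$. So every $v\in\operatorname{span}P$ satisfies

$$v=\sum_i\frac{E(\beta_i,v)}{E(\beta_i,dN_i)}\,dN_i.$$

For any $M\in\mathcal U$, apply this to $v=d(M/t_PM)$. All coefficients are nonpositive by (6), so $M=t_PM$. This proves the claim.

Let $\beta\in A^+$, $\theta\in\Theta$, $\delta\in\Delta$ and $l\notin J$. By the claim, $\operatorname{Ext}(\beta,\theta)=0$ and $\omega_l(\theta)=0$. Since $(P,\Delta)$ is a $c$-sequence, $\operatorname{Hom}(P,\delta)=0$, and hence $\operatorname{Hom}(\beta,\delta)=0$. Also $-\omega_l(\delta)\le0$. By (5), these facts give $\nu(A)\subset F(w)$.

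Each element of $\nu(A)$ spans a ray of $\mathcal F_c$: the functional $E(\beta,\cdot)$ spans a ray of $F(s_\beta c)$, and $-\omega_l$ spans a ray of $F(c)$. By the fan property these are rays of $F(w)$, so they span a face.

Finally, suppose $\operatorname{Hom}(A^+,M)=0$. The claim gives $\operatorname{Hom}(\boldsymbol\varepsilon,M)=0$, so $tM=0$ and Lemma 4.2 applies. ∎

*Proof of Theorem A(2).* Let $C=\nu(\operatorname{cone}A)$ have dimension $n-1$. It spans $\gamma^\perp$ for some $c$-root $\gamma$. Take $M\in\mathcal B_\gamma$ and $\beta\in A^+$. By Lemma 5.1, $M$ is $E(\beta,\cdot)$-semistable, so

$$\hom(\beta,M)=E(\beta,d(t_\beta M))\le0.$$

Thus $\operatorname{Hom}(A^+,M)=0$. By Lemma 5.3, $C$ is a facet of a maximal cone on which $\gamma\le0$.

The definition of the cones gives $\mathcal F_{c^{-1}}=-\mathcal F_c$. Applying the same argument to $c^{-1}$ and $-C$ yields a maximal cone on the other side of $C$. A fan has at most one on each side.

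Suppose $W$ is finite. A generic segment starting inside a maximal cone avoids all cones of codimension at least two, so it never leaves the support. The support is closed, so the fan is complete.

Suppose $W$ is infinite. Then some $v\ne0$ has $(v,v)\le0$. Replacing its coordinates by their absolute values, we may assume that they are nonnegative. If $v$ lay in $\operatorname{cone}A$ with $A$ compatible, it would lie in $\operatorname{cone}A^+$, and acuteness would give $(v,v)>0$. So $\nu(v)$ lies in no cone of $\mathcal F_c$. ∎

Let $\tau_i$ be the involution of $\Phi^+\cup\{-\alpha_1,\dots,-\alpha_n\}$ that fixes $-\alpha_j$ for $j\neq i$ and otherwise acts as $s_i$.

**Lemma 5.4.** *The map $\tau_1$ is a bijection from the compatible sets for $c$ to those for $s_1cs_1$.*

*Proof.* A Coxeter element and its inverse have the same compatible sets. So it suffices to show that $\tau_1A$ is compatible for $s_1cs_1$ whenever $A$ is compatible for $c$.

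If $\pm\alpha_1\notin A$, conjugate by $s_1$.

If $-\alpha_1\in A$, then $(\alpha_1,A^+)$ is a $c_{J\cup\{1\}}$-sequence. Its conjugate $(\alpha_1,s_1A^+)$ is acute, because $(\alpha_1,\beta)\le0$ for $\beta\in A^+$.

Suppose $\alpha_1\in A$, and put $B=A^+\setminus\{\alpha_1\}$. For $\beta\in B$,

$$0\le E(\beta,\alpha_1)=-\omega_1(s_1\beta)\le0.$$

So the entries after $\alpha_1$ are orthogonal to it, and we may order $A^+$ as $(B,\alpha_1)$. This is Hurwitz equivalent to $(\alpha_1,s_1B)$. Extend the latter on the right to a $c_J$-sequence of length $|J|$. By (2), every entry after $\alpha_1$ is killed by $\omega_1$. Hence $s_1B$ is an acute $c_{J\setminus\{1\}}$-sequence. ∎

*Remark.* By definition, the link of $-\alpha_i$ in the complex of compatible sets is the corresponding complex for $S\setminus\{s_i\}$. For finite $W$, this property and Lemma 5.4 characterise the cluster complexes of [FZ, Re], since successive maps $\tau_i$ take any vertex to a negative simple root.

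*Proof of Theorem A(3).* The first assertion follows from Lemmas 5.2 and 5.3.

Let $c=c_+c_-$, where $c_\pm$ is a product of commuting generators indexed by $I_\pm$. Put $\tau_+=\prod_{i\in I_+}\tau_i$. Since $c_+cc_+=c^{-1}$, Lemma 5.4 shows that $\tau_+$ permutes the compatible sets. It fixes $-\alpha_j$ for $j\in I_-$ and acts as $c_+$ on all other vertices.

The linear isomorphism $\Psi(v)=E(c_+v,\cdot)$ sends $\alpha_i$ to $-\omega_i$ for $i\in I_+$, and $\alpha_j$ to $\omega_j$ for $j\in I_-$. So $\Psi$ agrees with $\nu\circ\tau_+$ on every vertex. It therefore carries the cluster fan onto $\mathcal F_c$. ∎

## 6. Proof of Theorem A(4)

Add a reverse arrow $\bar h$ for each arrow $h$ of $Q$. Give the original arrows sign $+1$ and the new arrows sign $-1$. A *$\Pi$-module* is a finite-dimensional representation of this double quiver such that $\sum_h\operatorname{sign}(h)M_hM_{\bar h}=0$ at each vertex, where $h$ runs over the arrows ending there. Stability is defined as before. Every module is a $\Pi$-module, with the new arrows acting by zero, and it has the same submodules.

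**Lemma 6.1.** *Let $\alpha\in\Phi^+$, and let $M$ be an $x$-stable $\Pi$-module with $dM\in\mathbb R_{>0}\alpha$. Then $x(\beta)\ne0$ for every $\beta\in\operatorname{Inv}(s_\alpha)\setminus\{\alpha\}$.*

*Proof.* We use induction on the Coxeter length of $s_\alpha$. There is nothing to prove if $\alpha$ is simple. Otherwise choose $i$ with $(\alpha,\alpha_i)>0$, and put $\alpha'=s_i\alpha$. Then $s_{\alpha'}$ is shorter than $s_\alpha$ by two, and

$$\operatorname{Inv}(s_\alpha)=\{\alpha_i,\,-s_\alpha\alpha_i\}\cup s_i\operatorname{Inv}(s_{\alpha'}).$$

Since $x(\alpha)=0$, we have $x(s_\alpha\alpha_i)=x(\alpha_i)$. So it suffices to show that $x(\alpha_i)\ne0$, and to construct an $(x\circ s_i)$-stable $\Pi$-module $M'$ with $dM'=s_i\,dM$.

Let $M_i=\bigoplus_\lambda M_{(i,\lambda)}$. Let $\widetilde M$ be the $\Lambda$-graded space whose $\lambda$-component is the direct sum of the source spaces of all arrows ending at $(i,\lambda)$. The arrows give graded maps

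$$M_i\xrightarrow{\,f\,}\widetilde M\xrightarrow{\,g\,}M_i,$$

where the signs are included in $g$. The relations at the vertices $(i,\lambda)$ say that $gf=0$. The other relations involve $f$ and $g$ only through $fg$.

For a graded space $Y$, put $\|Y\|=\sum_\lambda d(\lambda)\dim Y_\lambda$. Then $\|M_i\|=\omega_i(dM)$ and $\|\widetilde M\|=\sum_{j\ne i}q_{ij}\,\omega_j(dM)$. So

$$2\|M_i\|-\|\widetilde M\|=(dM,\alpha_i)>0.$$

The submodule $\ker f$ and the quotient module $\operatorname{coker}g$ are supported on the vertices $(i,\lambda)$, while $M$ is not. By stability, $f$ is injective if $x(\alpha_i)\ge0$, and $g$ is surjective if $x(\alpha_i)\le0$. If $x(\alpha_i)=0$, then $gf=0$ would give $\|\widetilde M\|\ge2\|M_i\|$, a contradiction. So $x(\alpha_i)\neq0$.

The vector space dual of $M$ is a $(-x)$-stable $\Pi$-module with the same dimension vector. We may therefore assume that $x(\alpha_i)>0$, so that $f$ is injective.

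Define $M'$ by replacing $M_i$ with $\operatorname{coker}f$. Let $g'$ be the projection, and define $f'$ by $f'g'=fg$. Then $g'f'=0$, so $M'$ is a $\Pi$-module, and $dM'=s_i\,dM$.

Let $N'\subset M'$ be a submodule. Its spaces away from the vertices $(i,\lambda)$ determine a subspace $\widetilde N\subset\widetilde M$. Keep those spaces, and put $N_i=f^{-1}(\widetilde N)$. This defines a submodule $N\subset M$, because $fg(\widetilde N)=f'g'(\widetilde N)\subset\widetilde N$. Moreover,

$$\|N_i'\|\ge\|g'(\widetilde N)\|=\|\widetilde N\|-\|N_i\|.$$

So $dN'=s_i\,dN+r\alpha_i$ for some $r\ge0$, and

$$(x\circ s_i)(N')=x(N)-r\,x(\alpha_i)\le0.$$

Equality forces $r=0$ and $N\in\{0,M\}$, hence $N'\in\{0,M'\}$. So $M'$ is stable. ∎

*Proof of Theorem A(4).* Let $M\in\mathcal B_\alpha$ and $0\ne N\subsetneq M$. By (B1), $\operatorname{Hom}(\alpha,N)=0$ and $\operatorname{Ext}(N,\alpha)=0$, whereas $\hom(N,\alpha)>0$. By (5),

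$$\Omega(\alpha,dN)<0.\tag{7}$$

So $M$ is stable for $\Omega(\alpha,\cdot)$, which is Schofield's canonical weight [Sc].

Fix one member $M_\alpha\in\mathcal B_\alpha$, and put

$$D(\alpha)=\{x:M_\alpha\text{ is $x$-stable}\}.$$

This set is cut out of $\alpha^\perp$ by finitely many strict linear inequalities. So it is convex and open in $\alpha^\perp$, and it contains $\Omega(\alpha,\cdot)$. Its closure contains every $x$ for which $M_\alpha$ is semistable, as one sees by adding small positive multiples of $\Omega(\alpha,\cdot)$.

By Lemma 6.1, no $\beta\in\operatorname{Inv}(s_\alpha)\setminus\{\alpha\}$ vanishes anywhere on $D(\alpha)$. Hence

$$\Omega(\alpha,\beta)\,x(\beta)>0\qquad\text{for all }x\in D(\alpha).\tag{8}$$

By Lemma 5.1, every $(n-1)$-dimensional cone of $\mathcal F_c$ in $\alpha^\perp$ lies in the closure of $D(\alpha)$. ∎

## 7. Proof of Theorem B

The lift $\sigma_\alpha$ can be computed near any point of $D(\alpha)$. We show that the sets $D(\alpha)$ involved in a rank-two relation all accumulate at one codimension-two cone of $\mathcal F_c$, and we check the relation there.

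### 7.1 Signed lifts

Call $x\in V^*$ *generic* if it vanishes on no root. Generic points are dense, since $\Phi$ is countable. Put $e(x,\beta)=+1$ if $x(\beta)<0$, and $e(x,\beta)=-1$ if $x(\beta)>0$. For generic $x$ and any word $w=s_{i_1}\cdots s_{i_r}$, define

$$[w]_x=\prod_{l=1}^r\sigma_{i_l}^{\,e(x,\;s_{i_1}\cdots s_{i_{l-1}}\alpha_{i_l})}\in G.$$

This does not depend on the word. A subword $s_is_i$ receives opposite exponents. Consider the two sides of a braid relation of length $m$. The exponents on one side change sign at most once, because the corresponding roots are in angular order in a plane. The other side has the same exponents in reverse order. Up to the automorphism $\sigma_i\mapsto\sigma_i^{-1}$, we therefore need

$$a_1\cdots a_p\,a_{p+1}^{-1}\cdots a_m^{-1}=b_1^{-1}\cdots b_{m-p}^{-1}\,b_{m-p+1}\cdots b_m,$$

where $a_1\cdots a_m=b_1\cdots b_m$ is the braid relation in $G$. After clearing inverses, both sides are alternating words of length $m$, so they are equal.

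It follows that

$$[uv]_x=[u]_x\,[v]_{x\circ u},\tag{9}$$

and that $[w]_x$ depends only on the signs of $x$ on $\operatorname{Inv}(w)$.

Let $\alpha$ be a $c$-root, and let $x$ be generic and sufficiently close to a point of $D(\alpha)$. If $x(\alpha)<0$, then (8) shows that $[s_\alpha]_x$ is the element $\sigma_\alpha$ of (1). In particular, $\sigma_\alpha$ does not depend on the reduced word. The point $x\circ s_\alpha$ is close to the same point of $D(\alpha)$, and $[s_\alpha]_x[s_\alpha]_{x\circ s_\alpha}=1$ by (9). So for either sign of $x(\alpha)$,

$$[s_\alpha]_x=\sigma_\alpha^{\,e(x,\alpha)}.\tag{10}$$

### 7.2 Rank two

Let $u\in\mathrm{NC}$ have reflection length two. Order $\Delta_u$ as a $c$-sequence $(a,b)$ with product $u$. Choose $y$ in the relative interior of the face $F(u)\cap a^\perp\cap b^\perp$. The group $W_u$ fixes $y$.

**Lemma 7.1.** *We have $y\in D(a)\cap D(b)$. For every other positive root $\rho$ of $W_u$, the point $y$ lies in the closure of $D(\rho)$, and $z(a)<0<z(b)$ for all $z\in D(\rho)$.*

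*Proof.* Use the notation of Section 4 with $w=u$, and let $M$ be $y$-semistable. By Lemma 4.2, both $d(tM)$ and $-d(M/tM)$ lie in $\operatorname{cone}(\Theta\cup\{-a,-b\})$, and both are killed by $y$. Since $y$ is positive on $\Theta$, they lie in $\operatorname{cone}(-a,-b)$. Hence $tM=0$ and $dM\in\operatorname{cone}(a,b)$.

By Lemma 5.1, each $M\in\mathcal B_a$ is $y$-semistable. If $N\subset M$ has $y(N)=0$, then $N$ and $M/N$ are $y$-semistable. So $dN$ and $d(M/N)$ lie in $\operatorname{cone}(a,b)$, which forces $dN\in\mathbb Ra$. By (7), $N$ is $0$ or $M$. Thus all members of $\mathcal B_a$ are $y$-stable, and likewise for $\mathcal B_b$.

Now let $\rho=pa+qb$ with $p,q>0$. It occurs in the Hurwitz orbit of $(a,b)$, so $M_\rho$ is $y$-semistable by (B3). Hence $y$ lies in the closure of $D(\rho)$.

Since $E(a,\rho)=p>0$, some member of $\mathcal B_a$ has a nonzero map to $M_\rho$. This map is injective, because its source is $y$-stable and its target is $y$-semistable. Its image is a proper submodule, so $z(a)<0$ for $z\in D(\rho)$. Then $z(\rho)=0$ gives $z(b)>0$. ∎

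**Proposition 7.2.** *Every $c$-sequence $(\alpha,\beta)$ with product $u$ satisfies $\sigma_\alpha\sigma_\beta=\sigma_a\sigma_b$.*

*Proof.* Let $m\le\infty$ be the order of $u$. Let $b_1,b_2,\dots$ be one of the two alternating sequences in $a$ and $b$, and put $\rho_l=s_{b_1}\cdots s_{b_{l-1}}b_l$. Fix an integer $k$ with $2\le k\le m$.

Consider the word $s_{\rho_k}=s_{b_1}\cdots s_{b_k}\cdots s_{b_1}$. Applying each prefix to the root of the next letter gives the roots

$$\rho_1,\dots,\rho_{k-1},\ \rho_k,\ -s_{\rho_k}\rho_{k-1},\dots,-s_{\rho_k}\rho_1.\tag{11}$$

Each prefix fixes $y$, and $y\in D(a)\cap D(b)$. So for generic $x$ in a small open neighbourhood $O$ of $y$, formulas (9) and (10) compute $[s_{\rho_k}]_x$ letter by letter. The result is the corresponding word in $\sigma_a$ and $\sigma_b$, with exponents given by $e(x,\cdot)$ on the roots (11).

Choose $z\in D(\rho_k)\cap O$ with $z(b_1)\ne0$, and put $e=e(z,b_1)$. For $l<k$, the root $\rho_l$ is a nonnegative combination of $b_1$ and $\rho_k$, with positive coefficient on $b_1$. Since $z(\rho_k)=0$, we get $e(z,\rho_l)=e$ and $e(z,-s_{\rho_k}\rho_l)=-e$.

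Take a generic $x$ sufficiently close to $z$, with $x(\rho_k)<0$. By (10), $[s_{\rho_k}]_x=\sigma_{\rho_k}$. Therefore

$$\sigma_{\rho_k}=\sigma_{b_1}^{e}\cdots\sigma_{b_{k-1}}^{e}\;\sigma_{b_k}\;\sigma_{b_{k-1}}^{-e}\cdots\sigma_{b_1}^{-e}.\tag{12}$$

First let $b_1=a$. If $k<m$, Lemma 7.1 gives $e=+1$. If $k=m$, then $\rho_k=b$. Since $D(b)$ is open in $b^\perp$ and contains $y$, we can choose $z$ with $z(a)<0$, and again $e=+1$. Write $P_k=\sigma_a\sigma_b\sigma_a\cdots$, with $k$ factors. Then (12) gives $\sigma_{\rho_k}=P_kP_{k-1}^{-1}$, which also holds for $k=1$. Hence

$$\sigma_{\rho_{k+1}}\sigma_{\rho_k}=P_{k+1}P_{k-1}^{-1}=\sigma_a\sigma_b\qquad(1\le k<m).$$

Next let $m=\infty$ and $b_1=b$, and write $\rho'_k$ for the resulting roots. Lemma 7.1 gives $e=-1$. Write $P'_k=\cdots\sigma_b\sigma_a\sigma_b$, with $k$ factors. Then $\sigma_{\rho'_k}=(P'_{k-1})^{-1}P'_k$, so

$$\sigma_{\rho'_k}\sigma_{\rho'_{k+1}}=(P'_{k-1})^{-1}P'_{k+1}=\sigma_a\sigma_b\qquad(k\ge1).$$

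The Hurwitz orbit of $(a,b)$ consists of $(a,b)$, the pairs $(\rho_{k+1},\rho_k)$ with $1\le k<m$, and, when $m=\infty$, the pairs $(\rho'_k,\rho'_{k+1})$. By Proposition 4.3 these are all the $c$-sequences with product $u$. ∎

### 7.3 The isomorphism

By Proposition 7.2, the product $\sigma_{\beta_1}\cdots\sigma_{\beta_k}$ along a $c$-sequence is invariant under Hurwitz moves. By Proposition 4.3, it depends only on the product of the sequence in $W$. So $\langle\alpha\rangle\mapsto\sigma_\alpha$ defines a homomorphism $\varphi:G_c^*\to G$. It sends $\langle\alpha_i\rangle$ to $\sigma_i$.

We recall the standard construction of the map in the other direction. Let $i<j$ with $m=m_{ij}<\infty$, and take $(a,b)=(\alpha_i,\alpha_j)$. The relations $\langle\rho_{k+1}\rangle\langle\rho_k\rangle=\langle a\rangle\langle b\rangle$ give $\langle\rho_k\rangle=P_kP_{k-1}^{-1}$ by induction, where $P_k$ now denotes the alternating word in $\langle a\rangle$ and $\langle b\rangle$. Since $\rho_m=b$, we obtain $P_m=\langle b\rangle P_{m-1}$, which is the braid relation. So $\sigma_i\mapsto\langle\alpha_i\rangle$ defines a homomorphism $\psi:G\to G_c^*$.

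The new generator produced by a Hurwitz move is a conjugate of one old generator by the other or by its inverse. Every $c$-root is reached from $(\alpha_1,\dots,\alpha_n)$ by such moves, so $\psi$ is surjective. Since $\varphi\psi$ is the identity of $G$, the map $\psi$ is an isomorphism with inverse $\varphi$. ∎
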